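# Four-term progressions in $\mathbb Z_m^n$: quasipolynomial bounds for primes, exponential bounds for $m=4$ and $m=9$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p\ge5$, we prove that a subset of $\mathbb F_p^n$ with no four-term arithmetic progression has density at most $2\exp(-c_pn^c)$, where $c>0$ is absolute. The previous bound, due to Green and Tao, was $O_p(n^{-c})$. We also prove that such sets are exponentially small in $\mathbb Z_4^n$ and in $\mathbb Z_9^n$.

## 1. Introduction

Let $r_k(G)$ be the largest size of a subset of $G$ with no $k$ distinct elements in arithmetic progression. Croot, Lev and Pach [CLP] and Ellenberg and Gijswijt [EG] proved that $r_3(\mathbb Z_m^n)$ is exponentially smaller than $m^n$. What happens for longer progressions is the first open question listed in the survey [CLP2]. To my knowledge, the best results are as follows.

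* Pach and Palincza [PP] proved $r_6(\mathbb Z_6^n)\le 5.709^n$ for large $n$. This gives an exponential saving when $6\mid m$ and $k\le6$. No exponential saving was known for $k\ge4$ and a prime power $m\ge k$. (One is claimed for primes in [Li], but I cannot justify the rank estimate in its Lemma 1, and the later works [PP, CLP2] treat the question as open.)
* For primes $p\ge5$, Green and Tao [GT2] proved $r_4(\mathbb F_p^n)\ll_p p^n/n^c$.
* In the integers, quasipolynomial bounds were proved by Kelley and Meka [KM] for three terms, and recently by OpenAI [OAI] for every fixed length. No transference of these bounds to $\mathbb F_p^n$ is known to me.

**Theorem 1.1.** There is an absolute constant $C$ such that, for every prime $p\ge5$, every $A\subseteq\mathbb F_p^n$ of density $\alpha>0$ satisfies
$$\mathbb E_{x,d}\,1_A(x)1_A(x+d)1_A(x+2d)1_A(x+3d)\ \ge\ \exp\big(-C_p\log^C(2/\alpha)\big).$$
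Consequently $r_4(\mathbb F_p^n)\le 2p^n\exp(-c_pn^{1/C})$.

**Theorem 1.2.** We have $r_4(\mathbb Z_4^n)\le3\cdot3.98^n$. Moreover, for some $c>0$ and all large $n$,
$$r_4(\mathbb Z_9^n)\le(9-c)^n,\qquad r_{12}(\mathbb Z_{12}^n)\le(12-c)^n.$$

Every $m\ge4$ is divisible by $4$, $6$, $9$ or a prime $p\ge5$. Splitting into cosets, and using [PP] when $6\mid m$, gives the following.

**Corollary 1.3.** For every $m\ge4$ and all large $n$, $r_4(\mathbb Z_m^n)\le m^n\exp(-c_mn^{1/C})$. The saving is exponential if $m$ is divisible by $4$, $6$ or $9$.

I do not obtain an exponential saving for primes $p\ge5$, nor a new bound for longer progressions modulo such primes.

**Method and credit.** Theorem 1.1 is proved by constant-factor density increments on quadratic varieties. There are three main points.

1. High moments of the number of progressions starting at a point are controlled by the Fourier $\ell^3$ norms of products of translates.
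2. Without a density increment, these norms satisfy a nearly sharp upper bound. The number of new quadratic equations that must be tested does not depend on the number already present.
3. A random-sign argument turns this upper bound into a lower bound for the number of progressions.

The broad plan, of one-sided comparisons for products of translates and increments on polynomial cells, follows my understanding of the strategy of [OAI]. No result of that paper is used. Section 3 adapts the sifting and grid arguments of [KM, BS, KLM] to a pseudorandom majorant, in the spirit of [CFZ], and uses a Hölder argument going back to Shkredov [Sh]. Section 4 adapts arguments of Gowers [Go] and Green and Tao [GT1], and the rank reduction is as in [GT2]. Theorem 1.2 is proved independently in Section 6, by a two-level polynomial method based on the fibre decomposition of [CLP, EP].

## 2. Notation and two quoted results

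In Sections 2–5, fix a prime $p\ge5$ and put
$$J=10^9,\qquad \varepsilon=1/(30J).$$
We write $\operatorname{poly}(a,b,\dots)$ for a quantity bounded by $C_p(1+a+b+\cdots)^C$ with $C$ absolute. The letter $G$ denotes a space $\mathbb F_p^n$. Affine spaces are treated as vector spaces by choosing an origin.

Let $\omega=e^{2\pi i/p}$ and $\hat F(\xi)=\mathbb E_xF(x)\omega^{-\xi\cdot x}$. Norms of functions use averages, and norms of Fourier transforms use sums. For real $F$, the function $F\circ F(t)=\mathbb E_xF(x+t)F(x)$ has Fourier transform $|\hat F|^2$. For a positive integer $r$,
$$\mathbb E\psi^r=\sum_{\xi_1+\dots+\xi_r=0}\hat\psi(\xi_1)\cdots\hat\psi(\xi_r).\tag{2.1}$$

A function $\nu$ is **$\eta$-uniform** if $\|\widehat{\nu-1}\|_\infty\le\eta$. A function $F\ge0$ is **$k$-spread** if its mean on every affine subspace of codimension at most $k$ is at most $1$.

**Almost-periodicity** ([CS, Sa]; see [SS, Theorem 3.2] and [BS]). Let $\ell\ge1$ and $\tau>0$. Let $S_1,S_2,P\subseteq G$, with $S_1,S_2$ of density at least $e^{-\ell}$. There is a subspace $V$ of codimension $O_{p,\tau}(\ell^4)$ such that, for independent uniform $x\in S_1$, $y\in S_2$, $v\in V$,
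$$|\Pr(x-y\in P)-\Pr(x-y+v\in P)|\le\tau.$$

Suppose $P$ has density at most $\beta$ on all affine subspaces up to this codimension. Decomposing into level sets, we get for all $a,b:G\to[0,1]$
$$\mathbb E_{x,y}1_P(x-y)a(x)b(y)\le(\beta+\tau)\,\mathbb Ea\,\mathbb Eb+e^{-\ell}.\tag{2.2}$$

**Approximate homomorphisms.** Let $H$ be a finite $\mathbb F_p$-vector space, $E\subseteq H$ and $\xi:E\to G$. Suppose that at least $\delta|H|^3$ quadruples in $E$ satisfy both $a+b=c+d$ and $\xi(a)+\xi(b)=\xi(c)+\xi(d)$. Then $\xi$ agrees with an affine map at $(\delta/2)^{O_p(1)}|H|$ or more points.

This is a standard consequence of the Balog–Szemerédi–Gowers theorem and the polynomial Freiman–Ruzsa theorem [GGMT]. Those theorems give a coset of size at most $|H|$ containing $\delta'|H|$ points of the graph of $\xi$, where $\delta'\ge(\delta/2)^{O_p(1)}$. The fibres of this coset over $H$ have size at most $1/\delta'$, so it is covered by at most $1/\delta'$ graphs of affine maps.

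## 3. Spread functions

In the first lemma it is essential that $k$ does not depend on $B$.

**Lemma 3.1.** For $\ell,r\ge1$ there is an integer $k=\operatorname{poly}(\ell,r)$ with the following property. Let $B\ge2$, let $0\le\nu\le B$ be $B^{-k}$-uniform, and let $0\le F\le e^\ell\nu$ be $k$-spread. Then
$$\|F\circ F\|_r\le(1+\varepsilon)^2\qquad\text{and}\qquad\sum_\xi|\hat F(\xi)|^3\le5.$$

*Proof.* Increase $r$ so that it is an even integer with $r\ge\ell$ and $(1+\varepsilon)^r\ge8/\varepsilon$. Put
$$\beta_1=1-3\varepsilon/8,\qquad\beta_2=1-\varepsilon/4,\qquad t=\lceil32r\ell/\varepsilon\rceil.$$
Then $(\beta_1/\beta_2)^{t^2}\le e^{-4tr\ell}$.

The function $g=F\circ F$ is $k$-spread. So $P=\{g>1+\varepsilon\}$ has density at most $1-\varepsilon/2$ on every affine subspace of codimension at most $k$. For $\mathbf x,\mathbf y\in G^t$ let
$$\Gamma=\prod_{i,j\le t}1_P(x_i-y_j),\qquad w=\mathbb E_z\prod_{i\le t}\nu(x_i+z)\nu(y_i+z).$$

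Remove the factors of $\Gamma$ one at a time. When all variables except $x_i,y_j$ are fixed, the factors other than $1_P(x_i-y_j)$ have the form $a(x_i)b(y_j)$. So for large enough $k=\operatorname{poly}(\ell,r)$ we may apply (2.2) with $\tau=\varepsilon/8$ and error $e^{-3t^2}$. This gives
$$\mathbb E\Gamma\le\beta_1^{t^2}+t^2e^{-3t^2}\le2\beta_1^{t^2}.$$

Write $\eta=B^{-k}$. Parseval's identity gives $\|\nu\circ\nu-1\|_2\le3\eta B$. Since $\mathbb Ew=(\mathbb E\nu)^{2t}$ and $\mathbb Ew^2=\mathbb E(\nu\circ\nu)^{2t}$, we have $\mathbb E(w-1)^2\le\eta B^{O(t)}$. Hence $\mathbb E|w^r-1|\le\eta^{1/2}B^{O(rt)}$. For large enough $k$ it follows that
$$\mathbb E\Gamma w^r\le3\beta_1^{t^2}.$$

For $\mathbf z\in G^r$ let $U_{\mathbf z}(x)=\prod_iF(x+z_i)$ and $\sigma_{\mathbf z}=\mathbb EU_{\mathbf z}$. Let $\rho_{\mathbf z}$ be the probability that $x-y\in P$ when $x,y$ are drawn independently with density $U_{\mathbf z}/\sigma_{\mathbf z}$. Set $\rho_{\mathbf z}=0$ if $\sigma_{\mathbf z}=0$. Since $g(x-y)^r=\mathbb E_{\mathbf z}U_{\mathbf z}(x)U_{\mathbf z}(y)$, we have
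$$\mathbb Eg^r=\mathbb E\sigma^2,\qquad\mathbb Eg^r1_P=\mathbb E\rho\sigma^2.$$
Two applications of Jensen's inequality give
$$\rho_{\mathbf z}^{t^2}\sigma_{\mathbf z}^{2t}\le\mathbb E_{\mathbf x,\mathbf y}\Gamma\prod_iU_{\mathbf z}(x_i)U_{\mathbf z}(y_i).$$
Averaging over $\mathbf z$ and using $F\le e^\ell\nu$, we obtain
$$\mathbb E\rho^{t^2}\sigma^{2t}\le e^{2tr\ell}\,\mathbb E\Gamma w^r\le\beta_2^{t^2}.$$
Thus $\mathbb E\sigma^{2t}1_{\rho>\beta_2}\le1$, and so $\mathbb E\sigma^21_{\rho>\beta_2}\le1$. Therefore
$$\mathbb Eg^r\le(1+\varepsilon)^r+\mathbb Eg^r1_P\le(1+\varepsilon)^r+\beta_2\,\mathbb Eg^r+1.$$
Hence $\mathbb Eg^r\le(8/\varepsilon)(1+\varepsilon)^r\le(1+\varepsilon)^{2r}$, which is the first claim.

For the second, let $\psi$ be the real function with $\hat\psi=|\hat F|\hat F$. By (2.1), $\mathbb E\psi^r\le\mathbb Eg^r$. Also $\|\hat\psi\|_1=\mathbb EF^2\le(e^\ell B)^2$. So for large enough $k$,
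$$\mathbb E\nu\psi^r\le\mathbb E\psi^r+\eta\|\hat\psi\|_1^r\le2(1+\varepsilon)^{2r}.$$
Since $\mathbb EF\le1$, Hölder's inequality gives
$$\sum_\xi|\hat F(\xi)|^3=\mathbb EF\psi\le(e^\ell\,\mathbb E\nu\psi^r)^{1/r}\le e\sqrt2(1+\varepsilon)^2\le5.\qquad\square$$

**Lemma 3.2.** For $\ell\ge1$ there is $k=\operatorname{poly}(\ell)$ such that, if $0\le u\le e^\ell$ is $k$-spread and $a,b:G\to[0,1]$, then
$$\mathbb E_{x,y}u(x+y)a(x)b(y)\le(1+\varepsilon)^4\,\mathbb Ea\,\mathbb Eb+e^{-\ell}.$$

*Proof.* We may assume $b=1_S$. Choose an even $r=O(\ell)$ with $(1+\varepsilon)^{-r}\le e^{-3\ell}$. Let $k_0$ be given by Lemma 3.1 for $(3\ell,r)$.

Suppose $S$ has density at least $e^{-3\ell}$. For as long as possible, pass to an affine subspace of codimension at most $k_0$ on which the density of $S$ increases by a factor greater than $1+\varepsilon$. This ends at an affine subspace $Y$ of codimension at most $6\ell k_0/\varepsilon$. Remove $S\cap Y$ from $S$ and start again. We obtain a partition of $S$ into such pieces and a remainder of density less than $e^{-3\ell}$. The remainder contributes at most $e^{-2\ell}$.

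Take $k\ge k_0(1+6\ell/\varepsilon)$. Consider one piece, inside $Y=y_0+V$, and let $v$ be its indicator normalized to have mean $1$ on $Y$. Then $v\le e^{3\ell}$, and $v/(1+\varepsilon)$ is $k_0$-spread on $Y$. Let
$$\psi(x)=\mathbb E_{y\in Y}u(x+y)v(y).$$
Fix a coset $X$ of $V$, and identify $X$, $Y$ and $X+Y$ with $V$. Then $|\hat\psi|=|\hat u||\hat v|$. By (2.1), Cauchy–Schwarz, and Lemma 3.1 with $\nu=1$,
$$\|\psi\|_r\le\|u\circ u\|_r^{1/2}\|v\circ v\|_r^{1/2}\le(1+\varepsilon)^3.$$
So $\psi>(1+\varepsilon)^4$ on at most an $e^{-3\ell}$ fraction of each coset. Since $\psi\le e^\ell$, we get $\mathbb Ea\psi\le(1+\varepsilon)^4\mathbb Ea+e^{-2\ell}$. Sum over the pieces, weighted by their densities. $\square$

## 4. The large spectrum of a product of translates

Given functions $u_1,\dots,u_s$ on $G$, write
$$F_{\mathbf z}(x)=\prod_{i=1}^su_i(x+z_i).$$
Adding the same vector to every $z_i$ only translates $F_{\mathbf z}$. We therefore normalize $z_1=0$ and regard $\mathbf z$ as an element of $G^{s-1}$, unless stated otherwise.

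**Lemma 4.1.** Let $2\le s\le\ell$ and $u_1,\dots,u_s:G\to[0,1]$. There is a family $\mathcal L$ of at most $\exp(\operatorname{poly}(\ell))$ maps $\phi:G^{s-1}\to G$ with the following properties.

(a) For all but an $e^{-\ell}$ fraction of $\mathbf z$, every $\xi$ with $|\hat F_{\mathbf z}(\xi)|\ge e^{-\ell}$ equals $\phi(\mathbf z)$ for some $\phi\in\mathcal L$.

(b) For each $\phi\in\mathcal L$ there is a tuple $\Pi_\phi$ of $s-1$ quadratic forms and $\operatorname{poly}(\ell)$ linear forms such that, for every fixed $\mathbf z$, the value $\phi(\mathbf z)\cdot x$ is determined by $\Pi_\phi(x+z_1),\dots,\Pi_\phi(x+z_s)$.

*Proof.* Put $\theta=e^{-\ell}$. Call $(\mathbf z,\xi)$ *large* if $|\hat F_{\mathbf z}(\xi)|\ge\theta$. By Parseval there are at most $\theta^{-2}|G|^{s-1}$ large pairs. We cover them greedily by graphs of affine maps.

Suppose the set $E$ of those $\mathbf z$ that lie in an uncovered large pair $(\mathbf z,\xi(\mathbf z))$ has density at least $\theta$. For $t\in G$ put
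$$b_t(\mathbf z)=1_E(\mathbf z)\omega^{-\xi(\mathbf z)\cdot t},\qquad v_i(x)=u_i(x+t)u_i(x),\qquad\Psi_t(\mathbf z)=\mathbb E_x\prod_iv_i(x+z_i).$$
Expanding $|\hat F_{\mathbf z}(\xi(\mathbf z))|^2$ gives $\mathbb E_{t,\mathbf z}b_t(\mathbf z)\Psi_t(\mathbf z)\ge\theta^3$. Moreover,
$$\hat\Psi_t(\eta_2,\dots,\eta_s)=\hat v_1\Big(-\sum_{i\ge2}\eta_i\Big)\prod_{i\ge2}\hat v_i(\eta_i).$$

Let $\kappa=\theta^3/(2\sqrt s)$. Let $\Omega_t$ be the set of frequencies with $|\hat v_i(\eta_i)|\ge\kappa$ for all $i\ge2$, so that $|\Omega_t|\le\kappa^{-2s}$. The sum of $|\hat\Psi_t|^2$ outside $\Omega_t$ is at most $s\kappa^2$. Indeed, if the $i$th factor is small, bound it by $\kappa$, sum over $\eta_i$ using Parseval for $v_1$, and then sum over the other frequencies. By Cauchy–Schwarz,
$$|\mathbb E_{\mathbf z}b_t\Psi_t|\le\theta^3/2+\kappa^{-s}\|\hat b_t\|_\infty.$$
Hence $\mathbb E_t\|\hat b_t\|_4^4\ge(\theta^3\kappa^s/2)^4$.

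The left side is $|G|^{-3(s-1)}$ times the number of additive quadruples in $E$ respected by $\xi(\cdot)$. So some affine map
$$\phi(\mathbf z)=\xi_0+\sum_{i\ge2}\Lambda_iz_i$$
covers at least $e^{-\operatorname{poly}(\ell)}|G|^{s-1}$ new large pairs. After $\exp(\operatorname{poly}(\ell))$ such steps, (a) holds.

For (b), note that each chosen map satisfies $\mathbb E_{\mathbf z}|\hat F_{\mathbf z}(\phi(\mathbf z))|\ge\gamma$, where $\gamma=e^{-\operatorname{poly}(\ell)}$. Let $\Lambda_i^+$ and $\Lambda_i^-$ be the symmetric and antisymmetric parts of $\Lambda_i$, and let $P_i(x)=x\cdot\Lambda_i^+x$. Then
$$2x\cdot\Lambda_i^+y=P_i(x+y)-P_i(x)-P_i(y).\tag{4.1}$$
Fix suitable values of the $z_j$ with $j\ne i$ and write $y=z_i$. By (4.1) there are complex functions $a,b,c$, bounded by $1$, with
$$|\mathbb E_{x,y}a(x)b(y)c(x+y)\omega^{-x\cdot\Lambda_i^-y}|\ge\gamma.$$
Apply Cauchy–Schwarz in $y$, which duplicates $x$ to $x,x'$. Substitute $y=w-x-x'$ and fix the best $w$. For some $a',b'$ bounded by $1$, this gives
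$$\gamma^2\le|\mathbb E_{x,x'}a'(x)b'(x')\omega^{2x\cdot\Lambda_i^-x'}|\le p^{-\operatorname{rank}(\Lambda_i^-)/2}.$$
So $\Lambda_i^-$ has rank $\operatorname{poly}(\ell)$.

Let $\Pi_\phi$ consist of $P_2,\dots,P_s$ and the linear forms given by a basis of the span of $\xi_0$ and the images of the $\Lambda_i^-$. Property (b) follows from (4.1) and $z_1=0$. $\square$

## 5. Counting progressions on a quadratic variety

A *system* is a tuple $Q=(Q_1,\dots,Q_D)$ of polynomials of degree at most $2$. Its *rank* is the least rank of the quadratic part of a nontrivial linear combination, and is infinite if $D=0$. Restriction to codimension $j$ lowers the rank by at most $2j$. By Gauss sums, if the rank is at least $R$, then
$$p^D1_{\{Q=0\}}\text{ is }p^{D+j-R/2}\text{-uniform on every affine subspace of codimension }j.\tag{5.1}$$

**Lemma 5.1.** Let $C$ be the zero set of a system of $D$ polynomials on an affine space $Y$, and let $R\ge1$ be an integer. Then $Y$ can be partitioned into affine subspaces $Y'$ of codimension at most $DR$, such that each $C\cap Y'$ is either empty or the zero set on $Y'$ of a system of at most $D$ polynomials with rank at least $R$.

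*Proof.* A combination of rank less than $R$ is a function of at most $R$ linear forms. Split into their level sets. On each level set the combination is constant, so either there are no zeros or one equation can be discarded. Induct on $D$. $\square$

Let $Z=\{Q=0\}$. A **$K$-cell** is the intersection of $Z$ with an affine subspace and with the zero sets of at most $K$ further polynomials of degree at most $2$. Let $A\subseteq Z$ have relative density $\alpha=|A|/|Z|$. A **$(K,M)$-increment** is a $K$-cell $C$ with
$$|C|\ge p^{-M}|G|\qquad\text{and}\qquad|A\cap C|>(1+\varepsilon)\alpha|C|.$$

**Proposition 5.2.** For every integer $L\ge1$ there is $K=\operatorname{poly}(L)$ such that, for every $D_0$, there are $M,R=\operatorname{poly}(L,D_0)$ with the following property. Let $Q$ be a system of $D\le D_0$ polynomials with rank at least $R$. Suppose $A\subseteq Z$ has relative density $\alpha\ge e^{-L}$ and no $(K,M)$-increment. Then
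$$\mathbb E_{x,d\in G}\prod_{j=0}^31_A(x+jd)\ge\tfrac12\alpha^4p^{-3D}.$$

*Proof.* Put
$$\nu=p^D1_Z,\quad f=\alpha^{-1}1_A\nu,\quad B=e^Lp^{D_0},\quad q=10L,\quad s=Jq,\quad\lambda=(1+\varepsilon)^6.$$
Then $0\le f,\nu\le B$, $\mathbb Ef=\mathbb E\nu$ and $\lambda^{3s}\le2^q$. Let $k$ be given by Lemma 3.1 for $(\ell,r)=(sL,2)$, and set $K=sk$. Thus $K=\operatorname{poly}(L)$.

We also use a parameter $\ell_1=\operatorname{poly}(L,D_0)$, specified in Step 2. It does not depend on $M$ or $R$, which are chosen afterwards.

### Step 1. Comparison on cells

*If $M$ is large enough, then for every $K$-cell $C$ and all $a,b:G\to[0,1]$,*
$$\mathbb E_{x,y}(f1_C)(x+y)a(x)b(y)\le\lambda\,\mathbb E_{x,y}(\nu1_C)(x+y)a(x)b(y)+e^{-\ell_1}.\tag{5.2}$$

We may assume $B|C|>e^{-\ell_1}|G|$, since otherwise this is trivial. Then the affine subspace $Y$ defining $C$ has codimension $\operatorname{poly}(L,D_0)$. Choose $\ell_2=\operatorname{poly}(L,D_0)$ with $e^{\ell_2}\ge4Bp^Ke^{\ell_1}$, and let $k_2$ be given by Lemma 3.2 for $\ell_2$.

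Apply Lemma 5.1 to $C\subseteq Y$ with a sufficiently large rank $R'=\operatorname{poly}(L,D_0)$. Consider a piece $Y'$ meeting $C$, on which $C$ is defined by $D'\le D+K$ equations. On $Y'$ put $\nu'=p^{D'}1_C$ and $f'=\alpha^{-1}1_A\nu'$.

By (5.1), we can ensure that $\nu'$ is $\min(\varepsilon,e^{-\ell_2})$-uniform on every affine subspace $Y''\subseteq Y'$ of codimension at most $k_2$. For large enough $M=\operatorname{poly}(L,D_0)$, each $C\cap Y''$ is then a $K$-cell of size at least $p^{-M}|G|$. Since there is no increment, $f'/(1+\varepsilon)^2$ is $k_2$-spread on $Y'$.

Let $x,y$ range over parallel translates $X_1,X_2$ of $Y'$ with $X_1+X_2=Y'$. Lemma 3.2 and the uniformity of $\nu'$ give
$$\mathbb Ef'(x+y)a(x)b(y)\le\lambda\,\mathbb Ea\,\mathbb Eb+2e^{-\ell_2}\le\lambda\,\mathbb E\nu'(x+y)a(x)b(y)+4e^{-\ell_2}.$$
Multiply by $p^{D-D'}\le B$. As $Y'$ varies, the sets $X_1\times X_2$ are disjoint and cover all pairs with $x+y\in C$. Summing over them proves (5.2).

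### Step 2. An upper bound

For real functions $u_1,\dots,u_s$ define
$$N(u_1,\dots,u_s)=p^{-D(s-1)}\,\mathbb E_{\mathbf z}\sum_\xi|\hat F_{\mathbf z}(\xi)|^3.$$
The average is unchanged if $z_1$ is also allowed to vary, so $N$ is symmetric in its arguments. We claim that
$$N(u_1,\dots,u_s)\le4^q\qquad\text{whenever all }u_i\in\{f,\nu\}.\tag{5.3}$$

Write $\nu_{\mathbf z}(x)=\prod_i\nu(x+z_i)$. We first discard three sets of $\mathbf z$, each of density at most $B^{-3s}/3$.

**(i) Dependent equations.** Let $X_{\mathbf z}=\{x:Q(x+z_i)=Q(x)\text{ for }2\le i\le s\}$. It is defined by $D(s-1)$ affine equations. A fixed nontrivial combination of their linear parts vanishes with probability at most $p^{-R}$ over $\mathbf z$. Discard those $\mathbf z$ for which the linear parts are dependent. They have density at most $p^{Ds-R}$, which is small enough for large $R$.

**(ii) Unlisted frequencies.** Apply Lemma 4.1 to the functions $u_i/B$, with $\ell=\log(3p^kB^{3s})$. We get a family $\mathcal L$ of size at most $\exp(\operatorname{poly}(L,D_0))$. After discarding the exceptional $\mathbf z$, every $\xi$ with $|\hat F_{\mathbf z}(\xi)|\ge p^{-k}$ equals $\phi(\mathbf z)$ for some $\phi\in\mathcal L$.

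**(iii) Excess on cells.** For each $\Phi\subseteq\mathcal L$ with $|\Phi|\le k$, partition $Z$ according to the values of all $\Pi_\phi$ with $\phi\in\Phi$. The parts are $K$-cells. For a tuple $\mathbf C=(C_1,\dots,C_s)$ of parts, put
$$e_{\mathbf C}(\mathbf z)=\mathbb E_x\big(F_{\mathbf z}(x)-\lambda^s\nu_{\mathbf z}(x)\big)\prod_i1_{C_i}(x+z_i).$$
Then
$$\mathbb E_{\mathbf z}\max(e_{\mathbf C}(\mathbf z),0)\le s(\lambda B)^se^{-\ell_1}.$$
To see this, let all of $z_1,\dots,z_s$ vary, and average $\prod_i(u_i1_{C_i})(x+z_i)$ against the indicator of $\{e_{\mathbf C}>0\}$. Replace the $u_i$ by $\lambda\nu$ one at a time. When the $z_j$ with $j\ne i$ are fixed, the indicator is a function of $z_i$, and the other factors form a function of $x$ bounded by $(\lambda B)^s$. So each replacement is justified by (5.2), or is trivial if $u_i=\nu$.

There are at most $\exp(\operatorname{poly}(L,D_0))$ pairs $(\Phi,\mathbf C)$, and this bound does not involve $\ell_1$. By Markov's inequality we can therefore choose $\ell_1=\operatorname{poly}(L,D_0)$ so that, outside a set of $\mathbf z$ of density $B^{-3s}/3$,
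$$\sum_{\Phi,\mathbf C}\max(e_{\mathbf C}(\mathbf z),0)\le p^{-k}.\tag{5.4}$$

Now fix a $\mathbf z$ that was not discarded. The space $X=X_{\mathbf z}$ has codimension $D(s-1)$, and $\nu_{\mathbf z}=p^{D(s-1)}1_X\nu$. Define $F'=p^{-D(s-1)}F_{\mathbf z}$ on $X$. Then
$$0\le F'\le e^{sL}\nu,\qquad\hat F_{\mathbf z}(\xi)=\mathbb E_{x\in X}F'(x)\omega^{-\xi\cdot x}.$$

We show that $F'/(4\lambda^s)$ is $k$-spread on $X$. An affine subspace of codimension at most $k$ in $X$ has the form
$$Y_W=\{x\in X:\xi\cdot(x-x_0)=0\text{ for all }\xi\in W\},$$
where $x_0\in X$, $\dim W\le k$, and no nonzero $\xi\in W$ is constant on $X$. The mean of $F'$ on $Y_W$ is $\sum_{\xi\in W}\hat F_{\mathbf z}(\xi)\omega^{\xi\cdot x_0}$.

Let $W'$ be the span of those $\xi\in W$ with $|\hat F_{\mathbf z}(\xi)|\ge p^{-k}$. Then
$$\mathbb E_{Y_W}F'\le\mathbb E_{Y_{W'}}F'+1.$$
By (ii), $W'$ has a basis $\{\phi(\mathbf z):\phi\in\Phi\}$ with $|\Phi|\le k$. By Lemma 4.1(b), $Y_{W'}\cap\operatorname{supp}\nu_{\mathbf z}$ is a union of sets $\bigcap_i(C_i-z_i)$ belonging to this $\Phi$. So (5.4) gives
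$$\mathbb E_{Y_{W'}}(F'-\lambda^s\nu)\le|W'|p^{-k}\le1.$$
For large $R$, (5.1) gives $\mathbb E_{Y_{W'}}\nu\le2$. Hence $\mathbb E_{Y_W}F'\le2\lambda^s+2\le4\lambda^s$, as required.

For large $R$, (5.1) also shows that $\nu$ is $B^{-k}$-uniform on $X$. So Lemma 3.1 applies on $X$ to $F'/(4\lambda^s)$. Each character of $X$ has $p^{D(s-1)}$ extensions to $G$, and therefore
$$p^{-D(s-1)}\sum_\xi|\hat F_{\mathbf z}(\xi)|^3\le5(4\lambda^s)^3\le320\cdot2^q.$$
For discarded $\mathbf z$ we use $\sum_\xi|\hat F_{\mathbf z}(\xi)|^3\le B^{3s}$. Thus $N\le320\cdot2^q+1\le4^q$, proving (5.3).

### Step 3. Random signs

Put $h=f-\nu$ and $g=(f+\nu)/2$. For every sign vector $\sigma\in\{\pm1\}^s$, each function $u_i=g+\sigma_ih/2$ equals $f$ or $\nu$. So (5.3) applies to these functions.

Fix $\mathbf z$ and $\xi$. For $I\subseteq\{1,\dots,s\}$, let $c_I$ be the Fourier coefficient at $\xi$ of
$$\prod_{i\in I}h(x+z_i)\prod_{i\notin I}g(x+z_i).$$
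The products $\prod_{i\in I}\sigma_i$ are orthonormal, so
$$\mathbb E_\sigma|\hat F_{\mathbf z}(\xi)|^3\ge\Big(\sum_I4^{-|I|}|c_I|^2\Big)^{3/2}\ge\sum_I8^{-|I|}|c_I|^3.$$
Keep only the $\binom sq\ge J^q$ sets of size $q$, sum over $\xi$ and average over $\mathbf z$. By (5.3) and the symmetry of $N$,
$$N(\underbrace{h,\dots,h}_{q},\underbrace{g,\dots,g}_{s-q})\le(32/J)^q.\tag{5.5}$$

### Step 4. The count

For functions supported on $Z$, define
$$T(u_1,u_2,u_3)(x)=p^{-D}\,\mathbb E_d\,u_1(x+d)u_2(x+2d)u_3(x+3d).$$
This is also supported on $Z$, since a quadratic with three zeros on a line vanishes on that line.

Take $s$ triples $(u_{1i},u_{2i},u_{3i})$ and put $U_j(x)=\prod_iu_{ji}(x+jz_i)$. Writing the $s$ common differences as $d+z_i$, with $z_1=0$, gives
$$\mathbb E_x\nu(x)\prod_{i=1}^sT(u_{1i},u_{2i},u_{3i})(x)=p^{-D(s-1)}\,\mathbb E_{\mathbf z}\mathbb E_{x,d}\prod_{j=1}^3U_j(x+jd).$$
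The inner average equals $\sum_\xi\hat U_1(\xi)\hat U_2(-2\xi)\hat U_3(\xi)$. Since $2$ and $3$ are invertible, Hölder's inequality yields
$$\Big|\mathbb E\,\nu\prod_{i=1}^sT(u_{1i},u_{2i},u_{3i})\Big|\le\prod_{j=1}^3N(u_{j1},\dots,u_{js})^{1/3}.\tag{5.6}$$

Let $\Delta$ be any one of $T(h,f,f)$, $T(\nu,h,f)$ and $T(\nu,\nu,h)$. These three functions sum to $T(f,f,f)-T(\nu,\nu,\nu)$. Let $\Theta$ be $T$ evaluated with $g$ in the position of $h$ and with $\nu$ in the other two positions. By (5.3), (5.5) and (5.6),
$$|\mathbb E\,\nu\Delta^q\Theta^{s-q}|\le(512/J)^{q/3}\le100^{-q}.\tag{5.7}$$

Next we show that $\Theta$ is close to $1$ on $Z$. Let $Q^{(2)}$ be the homogeneous quadratic part of $Q$, and put $\nu_0=p^D1_{\{Q^{(2)}=0\}}$. Suppose $x,x+jd\in Z$ with $j\in\{1,2,3\}$. Then the other two points of the progression lie in $Z$ exactly when $Q^{(2)}(d)=0$. So if $g$ is in position $j$,
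$$\Theta(x)=\mathbb E_d\,g(x+jd)\nu_0(d)\qquad(x\in Z).$$
Both $\nu$ and $\nu_0$ are $\eta$-uniform with $\eta=p^{D-R/2}$, and $\mathbb Eg=\mathbb E\nu$. By Parseval, $\|(\Theta-1)1_Z\|_2\le2B\eta$. The same bound holds for $T(\nu,\nu,\nu)$.

Since $|\Delta|,|\Theta|\le B^3$, replacing $\Theta$ by $1$ in (5.7) costs at most $B^{O(s)}\eta$. For large enough $R=\operatorname{poly}(L,D_0)$ we therefore have
$$\mathbb E\nu\Delta^q\le2\cdot100^{-q},\qquad\mathbb Ef\,T(\nu,\nu,\nu)\ge0.9,\qquad\mathbb Ef\le2.$$
As $q=10L$ is even and $f\le e^L\nu$, Hölder's inequality gives
$$|\mathbb Ef\Delta|\le(\mathbb Ef)^{1-1/q}(e^L\,\mathbb E\nu\Delta^q)^{1/q}\le1/20.$$
Hence $\mathbb Ef\,T(f,f,f)\ge0.9-3/20\ge1/2$. The left side equals $\alpha^{-4}p^{3D}\,\mathbb E_{x,d}\prod_{j=0}^31_A(x+jd)$, which proves the proposition. $\square$

### Proof of Theorem 1.1

Let $L=\lceil\log(2/\alpha)\rceil$. Take $K$ from Proposition 5.2, put $D_0=K\lceil2L/\varepsilon\rceil$, and take the corresponding $M$ and $R$. All of these are $\operatorname{poly}(L)$.

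Start with the empty system on $\mathbb F_p^n$. Whenever $A\cap Z$ has a $(K,M)$-increment $C$, apply Lemma 5.1 with rank $R$ to $C$ inside its defining affine subspace, which has codimension at most $M$. Pass to a piece $Y'$ for which the density of $A$ in $C\cap Y'$ is at least its density in $C$. Take $Y'$ as the new ambient space and $C\cap Y'$ as the new $Z$.

Each step adds at most $K$ equations, lowers the dimension by at most $M+D_0R$, and multiplies the relative density by more than $1+\varepsilon$. So there are fewer than $2L/\varepsilon$ steps, and the number of equations never exceeds $D_0$.

The process ends in an affine subspace of codimension $\operatorname{poly}(L)$ where Proposition 5.2 applies. There, progressions in $A$ have density at least $\frac12e^{-4L}p^{-3D_0}$. Their density in $\mathbb F_p^n$ is thus at least $\exp(-\operatorname{poly}(L))$.

If $A$ has no nontrivial four-term progression, this density is at most $p^{-n}$. The bound on $r_4(\mathbb F_p^n)$ follows. $\square$

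## 6. Proof of Theorem 1.2

In this section $p\in\{2,3\}$. Functions $\mathbb F_p^n\to\mathbb F_p$ are identified with reduced polynomials. We repeatedly use the fact that summing a polynomial over $n$ of its variables lowers its degree by at least $(p-1)n$, where negative degree means the zero polynomial.

For $u,x\in\mathbb F_p^n$, write $(u,x)$ for $\tilde u+px\in\mathbb Z_{p^2}^n$, where $\tilde u\in\{0,\dots,p-1\}^n$ lifts $u$. The fibres of a set $A$ are $A_u=\{x:(u,x)\in A\}$.

### Modulus 4

Let $A\subseteq\mathbb Z_4^n$ have no four distinct elements in progression. Let $H$ denote binary entropy, and put $e=\lfloor0.446n\rfloor$. The polynomials of degree at most $n-e-1$ have codimension
$$\sum_{i\le e}\binom ni\le2^{H(0.446)n}\le1.99^n.$$
Let $\mathcal U=\{u:|A_u|>2\cdot1.99^n\}$. For $u\in\mathcal U$, those of these polynomials that are supported on $A_u$ form a space of dimension greater than $|A_u|/2$. This space cannot be self-orthogonal, so it contains $f,g$ with $\sum_xf(x)g(x)=1$. Define
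$$P_u(d)=\sum_xf(x)g(x+d).$$
Then $P_u(0)=1$, $P_u$ vanishes outside $A_u+A_u$, and $\deg P_u\le n-2e-2<0.108n$.

Consider the matrix $\mathsf M(u,v)=P_u(u+v)$, indexed by $\mathcal U$. Each row is a polynomial in $v$ of degree less than $0.108n$. So $\operatorname{rank}\mathsf M\le2^{H(0.108)n}$.

Suppose $u\ne v$ and $\mathsf M(u,v)\mathsf M(v,u)\ne0$. Then $u+v$ lies in both $A_u+A_u$ and $A_v+A_v$. So there are $a,b\in A$, in the fibres $u$ and $v$, such that $a+2(b-a)$ and $b+2(b-a)$ also lie in $A$. These four points form a progression with difference $b-a$ of order $4$, a contradiction.

Hence the entrywise product of $\mathsf M$ and its transpose is the identity matrix. It follows that
$$|\mathcal U|\le(\operatorname{rank}\mathsf M)^2\le2^{2H(0.108)n}\le1.99^n.$$
Therefore $|A|\le2^n|\mathcal U|+2^n\cdot2\cdot1.99^n\le3\cdot3.98^n$. $\square$

### Modulus 9

As in [PP], we use the supersaturation theorem of Fox and Lovász [FL]: a subset of $\mathbb F_3^n$ of density $\sigma$ contains at least $(\sigma/2)^{C_0}9^n$ solutions of $x+y+z=0$, with $C_0$ absolute.

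Fix $0<\delta<1/100$ so small that the number $W$ of monomials of degree at most $4\delta n$ satisfies $W^2\le e^{n/64}$ for large $n$. By Hoeffding's inequality, the polynomials of degree at most $(1+\delta)n$ and at most $5n/4$ have respective codimensions
$$t_1\le3^ne^{-\delta^2n/2},\qquad t_2\le3^ne^{-n/32}.$$

Suppose $A\subseteq\mathbb Z_9^n$ has no four distinct elements in progression and has density $\alpha\ge e^{-\gamma n}$. Here $\gamma>0$ is sufficiently small in terms of $\delta$ and $C_0$, and $n$ is large. Let $\mathcal U$ index the fibres of density at least $\alpha/2$, so that $|\mathcal U|\ge\alpha3^n/2$. We construct functions $f_0,\dots,f_3$ supported on $A$ for which
$$\Sigma=\sum_{a,d}f_0(a)f_1(a+d)f_2(a+2d)f_3(a+3d)$$
is both zero and nonzero.

If $a=(u,x)$ and $a+d=(v,y)$, then
$$a+2d=(-u-v,\ \kappa(u,v)-x-y),\qquad a+3d=(u,\ x+v-u).\tag{6.1}$$
The carry $\kappa$ satisfies $\kappa(u,u)=0$. Its $i$th coordinate depends only on $u_i$ and $v_i$, so has degree at most $4$.

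**The functions $f_0$ and $f_3$.** Fix $u\in\mathcal U$. By Gaussian elimination there is $I\subseteq A_u$, with $|I|\le t_1$, such that a polynomial of degree at most $(1+\delta)n$ supported on $A_u$ can be prescribed arbitrarily on $A_u\setminus I$. Repeat this with $A_u\setminus I$ in place of $A_u$ to get $I'$.

The set $A_u\setminus(I\cup I')$ has density at least $\alpha/4$. By supersaturation it contains a point $x_u$ for which
$$S_u=A_u\cap(-x_u-A_u)$$
has size at least $(\alpha/8)^{C_0}3^n$. Choose polynomials $g_u,g'_u$ of degree at most $(1+\delta)n$, equal to $1$ at $x_u$, and supported on $I\cup\{x_u\}$ and $I'\cup\{x_u\}$ respectively. Then $g_ug'_u=1_{\{x_u\}}$.

For each monomial $x^\mu$ of degree at most $2\delta n$, the function
$$P_\mu(u,w)=\sum_xx^\mu g_u(x)g'_u(x+w)$$
has degree at most $4\delta n$ in $w$. Its coefficients, over all $\mu$, form at most $W^2$ functions of $u$. Choose a function $\chi$ supported on $\mathcal U$ whose product with each of these coefficient functions has degree at most $5n/4$. This imposes at most $W^2t_2\le3^ne^{-n/64}$ linear conditions. So we can take $\chi$ with at least $\alpha3^n/4$ nonzero values. Put
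$$f_0(u,x)=\chi(u)g_u(x),\qquad f_3(u,x)=g'_u(x),$$
both zero for $u\notin\mathcal U$.

**The functions $f_1$ and $f_2$.** Let $A'=\{(u,y):\chi(u)\ne0,\ y\in S_u\}$. The bilinear form
$$\sum_{u,y}\chi(u)f_1(u,y)f_2(u,-x_u-y)\tag{6.2}$$
is nondegenerate on functions supported on $A'$. Requiring degree at most $5n/4$ in $u$ and at most $(1+\delta)n$ in $y$ imposes at most $3^n(t_1+t_2)<|A'|/2$ linear conditions. So there are such $f_1,f_2$ for which (6.2) is nonzero.

Terms of $\Sigma$ with $u\ne v$ vanish, because then $d$ has order $9$. By (6.1), the terms with $u=v$ sum to (6.2). Hence $\Sigma\ne0$.

**The degree count.** The function $\sum_yf_1(v,y)f_2(v',z-y)$ has degree at most $5n/4$ in each of $v$ and $v'$, and at most $2\delta n$ in $z$. Substitute $v'=-u-v$ and $z=\kappa(u,v)-x$. The result has the form $\sum_\mu x^\mu\Psi_\mu(u,v)$, with $\deg x^\mu\le2\delta n$ and $\deg\Psi_\mu\le5n/2+8\delta n$. Thus
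$$\Sigma=\sum_{u,v}\sum_\mu\chi(u)P_\mu(u,v-u)\Psi_\mu(u,v).$$
The summand has degree at most $15n/4+12\delta n<4n$ in the $2n$ variables $(u,v)$. So $\Sigma=0$, a contradiction. $\square$

### Modulus 12

Let $A\subseteq\mathbb Z_4^n\times\mathbb Z_3^n$ have density $\alpha\ge e^{-\gamma n}$, with $\gamma>0$ small and $n$ large. Pass to a coset of $\mathbb Z_4^n\times\mathbb Z_3^{n'}$ on which the density is at least $\alpha$, where $n'=\lfloor n/1000\rfloor$.

For at least an $\alpha/2$ fraction of $x\in\mathbb Z_4^n$, the fibre over $x$ has density at least $\alpha/2$. By [EG], each such fibre contains a line. There are at most $9^{n'}$ lines, so some line is shared by a set of $x$ of density at least $\alpha9^{-n'}/2>3\cdot0.995^n$.

By the result for modulus $4$, this set contains a coset of a cyclic group of order $4$. Its product with the line is a coset of a cyclic group of order $12$ contained in $A$. This completes the proof of Theorem 1.2. $\square$
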